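# Uniqueness and nondegeneracy of sign-changing solutions for the one-dimensional non-local Lane–Emden equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all solutions of $(-\Delta)^{1/2}u=|u|^{p-1}u$ on a bounded interval, with zero exterior data, for every $p>1$. For each $k\ge1$ there is exactly one solution with $k$ nodal regions, up to sign. It is nondegenerate and has Morse index $k$, and there are no other nontrivial solutions. The proof applies a double Moutard transformation to the extended linearized problem and exhibits an explicit positive supersolution of the transformed equation. It also determines the Fučík spectrum of the half-Laplacian on an interval, and all solutions of the corresponding nonlinear Steklov problem in the disk.

## 1. Introduction

This paper concerns the problem
$$(-\Delta)^{\frac12}u=f(u)\ \text{ in } I:=(-1,1),\qquad u=0\ \text{ in }\mathbb R\setminus I,\tag{1}$$
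where
$$f(t)=\alpha\,(t^+)^p-\beta\,(t^-)^p,\qquad p\ge1,\quad \alpha,\beta>0.$$
For $\alpha=\beta=1<p$ it is the non-local Lane–Emden problem, and for $p=1$ it defines the Fučík spectrum. By harmonic extension, (1) becomes a nonlinear Neumann problem in the half-plane, of the kind used to model corrosion.

DelaTorre, Mancini and Pistoia [7] studied (1) with the corrosion nonlinearity $\lambda(e^u-e^{-u})$. For small $\lambda$ they constructed solutions with any prescribed number of nodal regions, and they conjectured that the limiting configuration of peaks is unique. Behind this conjecture lies a basic question: *does the number of nodal regions determine the solution of a one-dimensional non-local problem?* For $-u''=|u|^{p-1}u$ the phase plane gives a positive answer. No such tool is available for (1).

The published uniqueness results we know of concern positive solutions. They include the theorem of Amick and Toland [1] on the Benjamin–Ono equation, the work of Frank, Lenzmann and Silvestre [12, 13] on ground states, and the results on least energy solutions in [8, 9]. The closest to ours is due to Fall and Weth [11], who proved that the fractional Lane–Emden problem on an interval has a unique positive solution, which is nondegenerate. These nondegeneracy proofs exploit monotonicity of the solution and the nodal structure of a second eigenfunction. Neither is available for a solution with many nodes. For radial sign-changing solutions, lower bounds on the Morse index are given in [10]. Even for the linear equation, the exact number of zeros of the eigenfunctions was found only recently by Zhang [20], improving a bound of Bañuelos and Kulczycki [2].

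Our purpose is to answer the question completely for (1). We will see that every nontrivial solution has finitely many zeros in $I$, all simple. We say that it has *type* $(k,\pm)$ if it has $k$ nodal regions and has sign $\pm$ on the leftmost one.

**Theorem 1.1.** *Let $p>1$. For every $k\ge1$, problem (1) has exactly one solution $u_k^+$ of type $(k,+)$ and exactly one solution $u_k^-$ of type $(k,-)$. There are no other nontrivial solutions. Moreover:*

- *$u_k^\pm$ is nondegenerate and has Morse index $k$;*
- *$u_k^\pm$ has exactly one critical point in each nodal region;*
- *$u_k^\pm$ is even if $k$ is odd, while $u_k^-(x)=u_k^+(-x)$ if $k$ is even. If $\alpha=\beta$, then $u_k^-=-u_k^+$.*

No symmetry, energy bound or index bound is assumed, and $p$ need not be close to a limiting value.

For the Fučík spectrum of fractional operators, a first nontrivial curve was found in [14], and curves near higher eigenvalues in [16]. In our setting we obtain all of it. Let $\mu_k$ be the $k$-th Dirichlet eigenvalue of $(-\Delta)^{1/2}$ on $I$.

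**Theorem 1.2.** *Let $p=1$. There are continuous functions $\lambda_k^\pm:(0,\infty)\to(0,\infty)$, with $\lambda_k^\pm(1)=\mu_k$ and $\lambda_k^+=\lambda_k^-$ for even $k$, such that (1) has a solution of type $(k,\pm)$ if and only if $\alpha=\lambda_k^\pm(\beta/\alpha)$. This solution is unique up to a positive factor.*

The method also works in the unit disk $\mathbb D\subset\mathbb C$, where Bryan and Vogelius [4] found explicit solutions for the corrosion nonlinearity.

**Theorem 1.3.** *Let $p>1$. Up to rotations, the problem*
$$\Delta v=0\ \text{ in }\mathbb D,\qquad \partial_\nu v=f(v)\ \text{ on }\partial\mathbb D$$
*has exactly one solution $v_1\in H^1(\mathbb D)$ with two boundary zeros. Every nontrivial solution in $H^1(\mathbb D)$ is a rotation of $m^{1/(p-1)}v_1(z^m)$ for some integer $m\ge1$.*

Theorems 1.1 and 1.2 follow by continuation in $p$ and $\beta/\alpha$ from the next statement, which is the core of the paper. The energy space $X$ is defined in Section 2.

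**Theorem 1.4.** *Let $p\ge1$ and let $u$ be any nontrivial solution of (1). If $w\in X$ satisfies*
$$(-\Delta)^{\frac12}w=f'(u)w\ \text{ in } I,\qquad \int_I f(u)w\,dx=0,\tag{2}$$
*then $w=0$.*

The proof uses both the homogeneity of $f$ and the order $1/2$. It does not cover the sinh nonlinearity or other fractional orders.

Section 2 fixes the notation and outlines the argument. Section 3 contains the pointwise estimates, and Section 4 proves Theorem 1.4. The continuation is carried out in Section 5, and Theorems 1.1 and 1.2 are deduced in Section 6. The disk is treated in the appendix.

## 2. Notation and preliminary results

Let $X=\{u\in H^{1/2}(\mathbb R):u=0\text{ in }\mathbb R\setminus I\}$, with scalar product $\langle u,v\rangle=\int_{\mathbb R}(-\Delta)^{1/4}u\,(-\Delta)^{1/4}v$ and norm $\|\cdot\|$. This space embeds compactly in $L^q(I)$ for every $q<\infty$. Solutions are weak solutions in $X$. The function $F(t)=\int_0^tf$ is convex and nonnegative, and
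$$tf(t)=(p+1)F(t),\qquad tf'(t)=pf(t).\tag{3}$$

We write $z=x+iy$ for points of the upper half-plane $\mathbb H$, and $U,V,W$ for the Poisson extensions of $u,v,w$. We set
$$\partial V=V_x-iV_y,\qquad r=\operatorname{dist}(z,\{\pm1\}),\qquad \ell=1+|\log y|.$$

The inverse $(-\Delta)^{-1/2}:L^2(I)\to X$ has kernel $G(x,t)$, where (see [5])
$$G(z,t)=\frac1\pi\log\left|\frac{1-tz+\sqrt{1-t^2}\sqrt{1-z^2}}{z-t}\right|.$$
The root $\sqrt{1-z^2}$ is holomorphic in $\mathbb H$ and positive on $I$. In particular, $(-\Delta)^{-1/2}$ maps $L^2(I)$ continuously into $L^\infty$. By [17] it maps $L^\infty(I)$ continuously into $C^{0,1/2}(\mathbb R)$. If $v=(-\Delta)^{-1/2}g$, differentiating $G$ gives
$$\partial V=\frac{K_v(z)}{\sqrt{1-z^2}},\qquad K_v(z)=\frac1\pi\int_I\frac{\sqrt{1-t^2}\,g(t)}{t-z}\,dt.\tag{4}$$

We extend the density $\sqrt{1-t^2}\,g(t)$ by zero and use three standard facts about Cauchy integrals.

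- If the density is bounded, then $K_v=O(\ell)$.
- If it is $C^{0,\tau}$ near a real point, with $0<\tau<1$, then $K_v$ is $C^{0,\tau}$ up to the boundary near that point (Privalov's theorem).
- If it is Lipschitz on $\mathbb R$, then $K_v'$ is the Cauchy integral of its derivative.

Let $u$ solve (1). Then $u$ is bounded, hence $u\in C^{0,1/2}(\mathbb R)$ and $K_u$ is Hölder continuous on $\overline{\mathbb H}$. Thus $u\in C^1(I)$, with $|u|\le C(1-x^2)^{1/2}$ and $|u'|\le C(1-x^2)^{-1/2}$. It follows that the density of $K_u$ is Lipschitz. Consequently, on bounded subsets of $\mathbb H$,
$$|U|\le Cr^{1/2},\qquad|\nabla U|\le Cr^{-1/2},\qquad|\nabla^2U|\le Cr^{-3/2}\ell.\tag{5}$$
Moreover, $U$ is $C^2$ up to the boundary away from $\pm1$ and from $Z:=\{x\in I:u(x)=0\}$. By odd reflection, $\nabla^jU=O(|z|^{-1-j})$ at infinity.

### 2.1. Outline of the proof of Theorem 1.4: the Moutard transformation

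Translation and scaling provide two harmonic functions,
$$\omega_1=U_x,\qquad \omega_2=U+(p-1)(xU_x+yU_y),\tag{6}$$
which satisfy the linearized boundary conditions but may be singular at $\pm1$. For an ordinary differential equation they would span the solutions of the linearized equation. We prove that they span $W$ in the present case too.

The role of their Wronskian is played by a function $D$ on $\mathbb H$. The double Moutard transformation associated with $\omega_1,\omega_2$ turns $W$ into a solution $\sigma$ of
$$\Delta\sigma+2(\Delta\log D)\,\sigma=0,$$
and it turns the oscillating Robin condition into the Dirichlet condition $\sigma=0$. This transformation is classical; see Taimanov and Tsarev [19].

The new points are that $D>0$ and that the transformed equation has an explicit positive supersolution, however many times $u$ changes sign. The Liouville argument of Berestycki, Caffarelli and Nirenberg [3] then gives $\sigma=0$.

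## 3. Choice of the auxiliary functions and pointwise estimates

In this section and the next, $u$ is a nontrivial solution of (1). We put
$$E=\frac12\int_IF(u)\,dx=\frac{\|u\|^2}{2(p+1)}>0,\qquad P=E+\frac12\operatorname{Im}\int_\infty^z(\partial U)^2\,d\zeta.$$
The function $P$ is harmonic, and
$$\nabla P=\big(-U_xU_y,\ \tfrac12(U_x^2-U_y^2)\big).\tag{7}$$
The following lemma combines forms of the Hamiltonian identity of [6] and the Pohozaev identity of [18].

**Lemma 3.1.** *The function $P$ is the Poisson integral of the function equal to $F(u)$ on $I$ and to $E$ elsewhere. Moreover, $\frac\pi4K_u(\pm1)^2=E$.*

*Proof.* The function $(\partial U)^2=K_u^2/(1-z^2)$ is $O(|z|^{-4})$ at infinity. It is real on $\{|x|>1\}$, and its imaginary part on $I$ is $2(F(u))'$. Hence $P=E$ on $\{|x|>1\}$ and $P=F(u)+c$ on $I$, for some constant $c$.

The numbers $K_u(\pm1)$ are real, and near $\pm1$ we have
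$$(\partial U)^2=\frac{K_u(\pm1)^2}{1-z^2}+O(r^{-1/2}).$$
The primitive $\frac12\log\frac{1+z}{1-z}$ of $(1-z^2)^{-1}$ has bounded imaginary part, equal to $0$ on $I$ and to $\pi/2$ on $\{|x|>1\}$. So $P$ is bounded, and $E-c=\frac\pi4K_u(\pm1)^2$.

It follows that $P-E$ is the Poisson integral of $(F(u)+c-E)\mathbf 1_I$. Since $P(iy)-E=O(y^{-3})$, this boundary function has integral zero. Thus $c=0$. ∎

**Lemma 3.2.** *For every $x\in I$,*
$$u'(x)^2+f(u(x))^2\ge\frac{4E}{\pi(1-x^2)}.\tag{8}$$
*The function $\tilde u(s)=u(-\cos s)$ belongs to $C^1([0,\pi])$, and all its zeros, including $0$ and $\pi$, are simple. In particular, $Z$ is finite and $|u|$ is comparable to $\sqrt{1-x^2}$ near $\pm1$.*

*Proof.* The harmonic measure of $\mathbb R\setminus I$ satisfies
$$H(z):=\frac1\pi\arg\frac{1+z}{1-z}\ge\frac{2y}{\pi|1-z^2|}.\tag{9}$$
Fix $x_0\in I$, put $t_0=u(x_0)$, and consider the bounded harmonic function
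$$R=P-F(t_0)-f(t_0)(U-t_0).$$
By convexity $R\ge0$ on $I$, and $R\ge E$ on $\{|x|>1\}$. Hence $R\ge EH$. Since $R(x_0,0)=0$ and $R_y(x_0,0)=\frac12\big(u'(x_0)^2+f(t_0)^2\big)$, we obtain (8).

Finally, $\tilde u'(s)=\operatorname{Re}K_u(-\cos s)$. This is nonzero at interior zeros by (8), and at the endpoints by Lemma 3.1. ∎

We now define
$$\rho=|\nabla U|^2,\qquad T=\tfrac12y\rho,\qquad \Gamma=P-T,$$
$$M=(p+1)P+UU_y-T,\qquad D=M+pT=(p-1)(P+T)+(2P+UU_y).$$
The vectors $\nabla U_x$ and $\nabla U_y$ are orthogonal and have equal length. Therefore
$$\Delta\rho=4|\nabla U_y|^2,\qquad|\nabla\rho|^2=\rho\Delta\rho,\qquad\nabla\rho\cdot\nabla U_y=\tfrac12U_y\Delta\rho.\tag{10}$$
Using (7), we also have
$$\Delta(UU_y)=\rho_y,\qquad\Delta T=-\Delta\Gamma=\tfrac y2\Delta\rho+\rho_y,\qquad\nabla\Gamma=-U_y\nabla U-\tfrac y2\nabla\rho.\tag{11}$$

**Lemma 3.3.** *In $\mathbb H$ we have $\Gamma>0$ and $D\ge M\ge(p+1)EH>0$. On $I$ we have $D=0$.*

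*Proof.* The Poisson kernel $\mathcal P_t(z)=y/(\pi|z-t|^2)$ satisfies $y|\nabla\mathcal P_t|=\mathcal P_t$, and the direction of $\nabla\mathcal P_t$ varies with $t$. Lemma 3.1 and (7) then give $T=y|\nabla P|<P$.

By (11), $\Delta M=-\frac y2\Delta\rho\le0$. By (5) and the decay at infinity, $M$ is bounded. On $I$ we have $D=M=(p+1)F(u)-uf(u)=0$, and on $\{|x|>1\}$ we have $M=(p+1)E$. The minimum principle, applied to the bounded superharmonic function $M-(p+1)EH$ with the two exceptional boundary points $\pm1$, completes the proof. ∎

### 3.1. A positive supersolution

Consider the symmetric bilinear expression
$$\mathcal B(\phi,\psi)=\phi\Delta\psi+\psi\Delta\phi-2\nabla\phi\cdot\nabla\psi.$$
Note that $\mathcal B(\phi,D)=D^2\,(\Delta+2\Delta\log D)(\phi/D)$.

**Proposition 3.4.** *Let $\Psi=\Gamma^{p/(p+1)}$ and $\mathbf n=\nabla\log\Psi$. Away from the isolated zeros of $\rho$,*
$$\mathcal B(\Psi,D)=-\Psi\left(\frac{y}{2\rho}\,|\nabla\rho-\rho\,\mathbf n|^2+\frac Mp\,|\mathbf n|^2\right).\tag{12}$$
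*In particular, $\mathcal B(\Psi,D)\le0$ in $\mathbb H$.*

*Proof.* By (7), $\mathcal B(P,P)=-\rho^2/2$. By (10) and (11),
$$\mathcal B(T,T)=y\rho\big(\tfrac y2\Delta\rho+\rho_y\big)-\tfrac12\big(y^2|\nabla\rho|^2+2y\rho\rho_y+\rho^2\big)=-\rho^2/2.$$
Hence $\mathcal B(\Gamma,P+T)=\mathcal B(P,P)-\mathcal B(T,T)=0$. Since $2P=\Gamma+(P+T)$, it follows that
$$\mathcal B(\Gamma,2P)=2\Gamma\Delta\Gamma-2|\nabla\Gamma|^2.$$
Next,
$$\mathcal B(\Gamma,U_y)=-U_y\big(\tfrac y2\Delta\rho+\rho_y\big)+U_y\rho_y+y\nabla\rho\cdot\nabla U_y=0,$$
so the product rule gives
$$\mathcal B(\Gamma,UU_y)=\Gamma\rho_y-2U_y\nabla U\cdot\nabla\Gamma.$$
Adding these identities and using (11), we find
$$\mathcal B(\Gamma,D)=y\nabla\rho\cdot\nabla\Gamma-\Gamma(y\Delta\rho+\rho_y),\qquad \Delta D=\tfrac{p-1}2\,y\Delta\rho+p\rho_y.$$
The chain rule now yields
$$\frac{\mathcal B(\Psi,D)}{\Psi}=\frac p{p+1}\,\frac{\mathcal B(\Gamma,D)}\Gamma+\frac{\Delta D}{p+1}-\frac Dp|\mathbf n|^2=y\nabla\rho\cdot\mathbf n-\frac y2\Delta\rho-\frac Dp|\mathbf n|^2.$$
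Substituting $D=M+\frac p2y\rho$ and $\Delta\rho=|\nabla\rho|^2/\rho$ gives (12). ∎

## 4. Properties of the linearized operator

We first state the Moutard transformation in the form we need. Let $J(a,b)=(-b,a)$. If $\phi,\psi$ are harmonic in $\mathbb H$, then $J(\phi\nabla\psi-\psi\nabla\phi)$ is a gradient. We denote a potential by $[\phi,\psi]$, so that
$$[\phi,\psi]_x=\psi\phi_y-\phi\psi_y,\qquad[\phi,\psi]_y=\phi\psi_x-\psi\phi_x.\tag{13}$$

**Lemma 4.1.** *Let $\omega_0,\omega_1,\omega_2$ be harmonic in $\mathbb H$. With indices modulo $3$, let $D_i=[\omega_{i+1},\omega_{i+2}]$, with any choice of additive constants, and let $S=\sum_i\omega_iD_i$. Then*
$$\nabla S=\sum_iD_i\nabla\omega_i,\qquad\mathcal B(S,D_0)=0.$$
*If $D_0>0$ and $S\equiv0$, then $c_1=D_1/D_0$ and $c_2=D_2/D_0$ are constant, and $\omega_0=-c_1\omega_1-c_2\omega_2$.*

*Proof.* The first identity follows from $\sum_i\omega_i\nabla D_i=0$. Put $j_i=J\nabla\omega_{i+1}\cdot\nabla\omega_{i+2}$ and $b=\sum_i\omega_ij_i$. From the definitions,
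$$\nabla D_i\cdot\nabla\omega_l=b\,\delta_{il}-j_i\omega_l,\qquad\Delta D_0=-2j_0.$$
Hence $\Delta S=2b$ and $\nabla D_0\cdot\nabla S=bD_0-j_0S$. These give $\mathcal B(S,D_0)=0$.

If $S\equiv0$, then $\omega_0=-c_1\omega_1-c_2\omega_2$ and $\nabla\omega_0=-c_1\nabla\omega_1-c_2\nabla\omega_2$. Inserting these into the formulas for $\nabla D_1$ and $\nabla D_2$ gives $\nabla D_i=c_i\nabla D_0$. This means $\nabla c_i=0$. ∎

From now on $\omega_1,\omega_2$ are the functions in (6). Direct differentiation, using (7) and (13), shows that we may take
$$[U_x,U]=2P+UU_y,\qquad[U_x,\,xU_x+yU_y]=P+T.$$
Therefore
$$[\omega_1,\omega_2]=D.\tag{14}$$

The next lemma says that the fractional normal derivative of $w$ vanishes. For positive solutions this step also appears in [11].

**Lemma 4.2.** *Let $w$ satisfy (2). Then $W$ is $C^1$ up to the boundary away from $Z\cup\{\pm1\}$, and on bounded subsets of $\mathbb H$,*
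$$|W|\le Cr^{5/4},\qquad|\nabla W|\le Cr^{1/4}\ell.\tag{15}$$

*Proof.* Since $f'(u)$ is bounded, $w\in C^{0,1/2}(\mathbb R)$ and $K_w=O(\ell)$. Outside any fixed neighborhood of $Z$, Lemma 3.2 gives
$$|(f'(u))'|=(p-1)f'(u)\,|u'/u|\le C(1-x^2)^{-1}.$$
So the density of $K_w$ is locally $C^{0,1/2}$ on $\mathbb R\setminus Z$. Then (4) gives $|w'|\le C(1-x^2)^{-1/2}$ away from $Z$, and the density is in fact locally Lipschitz on $\mathbb R\setminus Z$. Thus $K_w$ is $C^{0,3/4}$ up to the boundary away from $Z$.

We now repeat the proof of Lemma 3.1 with $\partial U\,\partial W$ in place of $(\partial U)^2$. This product is real on $\{|x|>1\}$ and has imaginary part $(f(u)w)'$ on $I\setminus Z$. Its primitive is continuous at the points of $Z$, because $K_w=O(\ell)$. We obtain
$$\pi K_u(\pm1)K_w(\pm1)=\int_If(u)w\,dx=0.$$
Hence $K_w(\pm1)=0$, and (15) follows from (4). ∎

*Proof of Theorem 1.4.* We apply Lemma 4.1 with $\omega_0=W$ and $D_0=D$.

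**Step 1.** *The functions $D_1$ and $D_2$ can be chosen to vanish on $\mathbb R$.*

For $i=0,1,2$ we have
$$\omega_i=0\ \text{ on }\{|x|>1\},\qquad-\partial_y\omega_i=f'(u)\,\omega_i\ \text{ on } I\setminus Z.$$
For $\omega_2$, this follows from $-\partial_y\omega_2=pf(u)+(p-1)xf'(u)u'$ and (3). By (13), $\partial_xD_1=\partial_xD_2=0$ on $\mathbb R$ outside a finite set.

By (5) and (15), $|\nabla D_i|\le Cr^{-1/4}\ell\le Cy^{-1/4}\ell$ on bounded sets, for $i=1,2$. This bound is integrable in $y$, so $D_1$ and $D_2$ extend continuously to $\overline{\mathbb H}$. Their traces are therefore constant, and we normalize them to be zero. Integrating in $y$, and using $r(x,t)\ge(t/y)\,r(x,y)$ for $t\le y$, we get
$$|D_1|+|D_2|\le Cy\,r^{-1/4}\ell\quad\text{on bounded sets.}\tag{16}$$

**Step 2.** *The function $\sigma=S/D$ has the following properties:*

- *(a) $\sigma=O(y\ell^2)$ near each real point other than $\pm1$;*
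- *(b) $\sigma=O(r^{1/4}\ell)$ near $\pm1$;*
- *(c) $\sigma\to0$ at infinity.*

By Lemma 3.3 and (9), $D\ge cy/r$ on bounded sets.

Near a point of $I$, all three functions $D_i$ vanish on the boundary and have gradient $O(\ell)$. So $S=0$ on the boundary and $\nabla S=\sum_iD_i\nabla\omega_i=O(y\ell^2)$. Thus $S=O(y^2\ell^2)$, which gives (a) there. Near a point of $\{|x|>1\}$, (a) follows from $D\ge c$, $W=O(y)$ and (16).

Property (b) follows from $\sigma=W+(\omega_1D_1+\omega_2D_2)/D$ together with (5), (15) and (16).

At infinity, $\omega_i=O(|z|^{-1})$ and $\nabla D_i=O(|z|^{-3})$, so each $D_i$ is bounded. Since $D\to(p+1)E$, property (c) follows.

**Step 3.** *We have $S\equiv0$.*

Put $q=S/\Psi$ and $a=\Psi/D$, so that $aq=\sigma$. By Lemma 4.1 and Proposition 3.4,
$$q\operatorname{div}(a^2\nabla q)=q\,\frac{\Psi\,\mathcal B(S,D)-S\,\mathcal B(\Psi,D)}{D^3}\ge0.$$
Multiply by $\chi^2$, where $\chi$ is Lipschitz with compact support in $\mathbb H$. Integration by parts and the Cauchy–Schwarz inequality give
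$$\int_{\mathbb H}\chi^2a^2|\nabla q|^2\le4\int_{\mathbb H}\sigma^2|\nabla\chi|^2.\tag{17}$$
Let $\eta:[0,\infty)\to[0,1]$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Take
$$\chi=\eta(y/\varepsilon)\,\eta(r/\delta)\,\big(1-\eta(\delta|z|)\big).$$
For fixed $\delta$, the derivative of the first factor contributes $O(\varepsilon|\log\varepsilon|^4)$ to the right side of (17), by (a). By (b), the other two factors contribute at most
$$C\delta^{1/2}|\log\delta|^2+C\sup_{|z|\ge1/\delta}\sigma^2.$$
Letting $\varepsilon\to0$ and then $\delta\to0$, and using (c), we find that $q$ is constant. At infinity $S\to0$ and $\Gamma\to E$, so $q=0$.

**Step 4.** By Lemma 4.1, $W=-c_1\omega_1-c_2\omega_2$ with constants $c_i=D_i/D$. On $\{|x|>1\}$ we have $D_1=D_2=0$ and $D=(p+1)E$. Hence $c_1=c_2=0$, and $w=0$. ∎

## 5. Continuation argument

Continuation in the exponent was used for positive solutions in [11]. Here we need in addition that the type is preserved and that it controls the size of the solution.

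For $\theta=(p,\gamma)\in\Pi:=[1,\infty)\times(0,\infty)$, let $h_\theta(t)=(t^+)^p-\gamma(t^-)^p$. Let $\mathcal S$ be the set of triples $(\theta,\lambda,u)\in\Pi\times(0,\infty)\times X$ such that
$$(-\Delta)^{\frac12}u=\lambda h_\theta(u)\ \text{ in } I,\qquad\|u\|=1.$$
By Lemma 3.2, $\mathcal S$ is the disjoint union of the subsets $\mathcal S_k^\pm$ on which $u$ has type $(k,\pm)$.

**Lemma 5.1.** *Each $\mathcal S_k^\pm$ is open and closed in $\mathcal S$, and its projection to $\Pi$ is proper.*

*Proof.* Let $(\theta_n,\lambda_n,u_n)\to(\theta,\lambda,u)$ in $\mathcal S$. By Section 2, $u_n\to u$ uniformly and $(u_n)$ is bounded in $C^{0,1/2}(\mathbb R)$. The densities in (4) then converge in $C^{0,1/4}(\mathbb R)$, so $K_{u_n}\to K_u$ uniformly. Thus $\tilde u_n\to\tilde u$ in $C^1([0,\pi])$. By Lemma 3.2, $u_n$ has the same type as $u$ for large $n$. This proves the first claim.

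For the second, let $(\theta_n,\lambda_n,u_n)\in\mathcal S_k^\pm$ with $\theta_n\to\theta\in\Pi$, and put $g_n=\lambda_nh_{\theta_n}(u_n)$. Along a subsequence, $u_n\to u$ weakly in $X$ and strongly in every $L^q(I)$ with $q<\infty$. We claim that $u\ne0$.

Suppose that $u=0$. Each $u_n$ has a nodal region of length at least $2/k$. After passing to a subsequence, there is a fixed open interval $I_0\subset I$ on which no $u_n$ vanishes. Choose $0\le\phi\in C_c^\infty(I_0)$ with $\phi=1$ on a smaller interval $I_1$. Then
$$\|\phi g_n\|_{L^1}=|\langle u_n,\phi\rangle|\to0.$$
The commutator of $(-\Delta)^{1/2}$ with multiplication by $\phi$ is bounded on $L^2(\mathbb R)$, since its Fourier kernel is dominated by $C|\xi-\xi'|\,|\hat\phi(\xi-\xi')|$. Therefore
$$(-\Delta)^{\frac12}(\phi u_n)=\phi g_n+e_n,\qquad\|e_n\|_{L^2(\mathbb R)}\to0.$$
Up to sign, $(\phi u_n)'$ is the Hilbert transform of this function. The Hilbert transform is of weak type $(1,1)$ and is bounded on $L^2$. Hence both $u_n'$ and $g_n$ tend to zero in measure on $I_1$. This contradicts (8), which gives $(u_n')^2+g_n^2\ge\frac2{\pi(p_n+1)}$.

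So $u\ne0$, and $\lambda_n=\big(\int_Iu_nh_{\theta_n}(u_n)\big)^{-1}$ converges to some $\lambda\in(0,\infty)$. Then $g_n\to\lambda h_\theta(u)$ in $L^2(I)$, and $u_n\to u$ in $X$. The limit lies in $\mathcal S_k^\pm$ by the first claim. ∎

**Lemma 5.2.** *The projection $\mathcal S\to\Pi$ is a local homeomorphism.*

*Proof.* Fix $(\theta_0,\lambda_0,u_0)\in\mathcal S$ and write $f=\lambda_0h_{\theta_0}$. The set $\mathcal S$ is the zero set of the continuous map
$$N_\theta(\lambda,u)=\Big(u-\lambda(-\Delta)^{-\frac12}h_\theta(u),\ \|u\|^2-1\Big).$$
Its linearization in $(\lambda,u)$ at the given point is
$$L(\nu,w)=\Big(w-(-\Delta)^{-\frac12}\big(f'(u_0)w\big)-\frac\nu{\lambda_0}u_0,\ 2\langle u_0,w\rangle\Big),$$
a Fredholm operator of index zero.

Suppose that $L(\nu,w)=0$. Then $\int_If(u_0)w=\langle u_0,w\rangle=0$. Pairing the first component with $u_0$ and using (3) gives $\nu=0$. Theorem 1.4 then gives $w=0$. So $L$ is invertible.

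Since $u_0\ne0$ almost everywhere in $I$, Vitali's theorem shows that $h_\theta'(v)\to h_{\theta_0}'(u_0)$ in $L^4(I)$ as $(\theta,v)\to(\theta_0,u_0)$ in $\Pi\times X$. This holds also when $p_0=1$. By Hölder's inequality, $N_\theta-L$ has an arbitrarily small Lipschitz constant on a small ball around $(\lambda_0,u_0)$, for all $\theta$ close to $\theta_0$. The contraction principle gives a unique zero of $N_\theta$ in that ball, depending continuously on $\theta$. ∎

## 6. Proof of the main theorems

We use the following result on the linear problem. *The Dirichlet eigenvalues $\mu_k$ of $(-\Delta)^{1/2}$ on $I$ are simple* [15], *and the $k$-th eigenfunction has exactly $k-1$ zeros in $I$* [20, Theorem 1.3].

By Lemmas 5.1 and 5.2, the projection $\mathcal S_k^\pm\to\Pi$ is a proper local homeomorphism. Since $\Pi$ is connected, all its fibers have the same finite cardinality. By the result just quoted, the fiber over $(1,1)$ is a single point. Hence $\mathcal S_k^\pm$ is the graph of a continuous map
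$$\Pi\ni\theta\mapsto\big(\lambda_{k,\theta}^\pm,\ v_{k,\theta}^\pm\big).$$

*Proof of Theorem 1.2.* Set $\lambda_k^\pm(\gamma)=\lambda^\pm_{k,(1,\gamma)}$. For $p=1$, positive multiples of solutions are solutions, so the existence and uniqueness statements follow. For even $k$, the reflection $x\mapsto-x$ exchanges the types $(k,+)$ and $(k,-)$. This gives $\lambda_k^+=\lambda_k^-$. ∎

*Proof of Theorem 1.1.* Let $\theta=(p,\beta/\alpha)$. A function $u\ne0$ solves (1) if and only if $(\theta,\alpha\|u\|^{p-1},u/\|u\|)\in\mathcal S$. So the only solution of type $(k,\pm)$ is
$$u_k^\pm=\big(\lambda_{k,\theta}^\pm/\alpha\big)^{1/(p-1)}\,v_{k,\theta}^\pm.$$
The symmetry statements follow from uniqueness.

If $w\in X$ solves the linearized equation at $u=u_k^\pm$, then $\int_If(u)w=\langle u,w\rangle=p\int_If(u)w$. Thus (2) holds and $w=0$. This proves nondegeneracy.

To compute the Morse index, put $m_\theta=\lambda h_\theta(v)/v$, where $(\lambda,v)=(\lambda_{k,\theta}^\pm,v_{k,\theta}^\pm)$. This weight is positive almost everywhere and depends continuously on $\theta\in\Pi$ in $L^4(I)$. So the eigenvalues $\Lambda_1(\theta)\le\Lambda_2(\theta)\le\dots$ of
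$$(-\Delta)^{\frac12}w=\Lambda\,m_\theta w,\qquad w\in X,$$
are continuous on $\Pi$. One of them always equals $1$, and the Morse index of $u_k^\pm$ is $\#\{j:\Lambda_j<p\}$.

At $\theta=(1,1)$ we have $\Lambda_j=\mu_j/\mu_k$. Hence $\Lambda_k=1<p<\Lambda_{k+1}$ for nearby $\theta$ with $p>1$. By nondegeneracy, no $\Lambda_j$ equals $p$ on the connected set $\Pi\cap\{p>1\}$. The index is therefore $k$ throughout this set.

Finally, Lemma 3.3 and (9) give $D_y>0$ on $I\setminus Z$. By (13) and (14), this reads
$$p\,(u')^2-uu''>0.$$
So every critical point of $u$ is a strict local maximum of $|u|$, and each nodal region contains exactly one. ∎

## Appendix: The case of the disk

*Proof of Theorem 1.3.* Put $U(z)=v(e^{iz})$. The trace $u$ is a $2\pi$-periodic solution of $(-\Delta)^{1/2}u=f(u)$. For the continuation we allow $p\ge1$. By the $L^q$ theory of the conjugate function, $u\in W^{2,q}$ for all $q<\infty$. The regularity statements of Sections 2 and 4 hold as at interior points of $I$. Gradients of bounded periodic harmonic functions decay exponentially as $y\to\infty$. A bar denotes the mean over a period.

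**Step 1: pointwise estimates.** Let $u\ne0$ and $E=\overline{F(u)}$, and define $P$ as before, integrating from $i\infty$. Then $P$ is the bounded harmonic extension of $F(u)$.

The function $R$ of Lemma 3.2 is nonnegative and vanishes at $(x_0,0)$. Its mean satisfies $\bar R\ge E-\bar uf(t_0)$. Harnack's inequality in the disk gives $R_y(x_0,0)\ge\bar R/2$, so
$$(u')^2+f(u)^2\ge E-\bar u\,f(u).\tag{18}$$
Thus the zeros of $u$ are simple. Since $\overline{f(u)}=0$, there are $2m\ge2$ of them in a period.

As before, $\Gamma>0$. The function $M$ is bounded, periodic and superharmonic. It vanishes on $\mathbb R$ and tends to $(p+1)E$ as $y\to\infty$. Hence $D\ge M\ge c\min\{y,1\}$, and Proposition 3.4 applies.

**Step 2: the linearized equation.** Let $w$ be a periodic solution of the linearized equation with $\overline{f(u)w}=0$. Normalize $D_1$ and $D_2$ to vanish on $\mathbb R$. Under the shift $x\mapsto x+2\pi$, with $\tau=2\pi(p-1)$, the function $\omega_2$ becomes $\omega_2+\tau\omega_1$ and $D_1$ becomes $D_1-\tau D_2$. The other functions are unchanged. So $S$ is periodic.

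The quotient $\sigma=S/D$ is $O(y\ell^2)$ near $y=0$ and is bounded for $y\ge1$. We use (17) on the cylinder, with $\chi=\eta(y/\varepsilon)(1-\eta(\delta y))$, and find that $q$ is constant. It vanishes at boundary points where $u\ne0$, so $S\equiv0$.

By Lemma 4.1, $w=c_1u'+c_2\big(u+(p-1)xu'\big)$ for some constants $c_1,c_2$. If $p>1$, periodicity gives $c_2=0$. If $p=1$, the condition $\overline{f(u)w}=0$ does. Thus $w\in\mathbb Ru'$.

**Step 3: continuation.** Let $\mathcal S_m$ be the set of $(\theta,\lambda,u)\in\Pi\times(0,\infty)\times H^1(S^1)$ such that $u$ has $2m$ zeros and
$$(-\Delta)^{\frac12}u=\lambda h_\theta(u),\qquad\int_{S^1}u\,(-\Delta)^{\frac12}u=1,\qquad u(0)=0<u'(0).$$
Convergent sequences of solutions converge in $C^1$, so the number of zeros is locally constant.

Over a compact subset of $\Pi$ the means $\bar u$ are bounded. Otherwise $u_n/|\bar u_n|\to\pm1$ in every $L^q$ along some sequence, contradicting $\overline{h_{\theta_n}(u_n)}=0$. The proof of Lemma 5.1, with (18) in place of (8), then shows that $\mathcal S_m\to\Pi$ is proper.

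Near a point $(\theta_0,\lambda_0,u_0)\in\mathcal S_m$, add a term $\kappa u_0'$ to the right side of the equation, with a new unknown $\kappa\in\mathbb R$. Keep the normalization and the condition $u(0)=0$. The linearization maps $H^1\times\mathbb R^2$ to $L^2\times\mathbb R^2$ and has index zero.

For an element of its kernel, testing with $u_0'$ and then with $u_0$ shows that the variations of $\kappa$ and $\lambda$ vanish. Step 2 and $w(0)=0$ then give $w=0$. As in Lemma 5.2, the modified system has a unique nearby solution for $\theta$ near $\theta_0$. Testing its equation with $u'$ gives $\kappa\int u_0'u'=0$, so $\kappa=0$.

Thus $\mathcal S_m\to\Pi$ is a proper local homeomorphism. Its fiber over $(1,1)$ consists of one multiple of $\sin mx$, so every fiber is a single point. For $p>1$, rescaling gives exactly one solution with $2m$ boundary zeros, up to rotations. Since $m^{1/(p-1)}v_1(z^m)$ is such a solution, the theorem follows. ∎
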